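\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\T{\mathbb{T}}
\def\p{\partial}
\def\W{\mathcal{W}}
\def\A{\mathcal{A}}
\def\bA{\mathbb{A}}
\def\bB{\mathbb{B}}
\def\bG{\mathbb{G}}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Analytic branches of 3D gravity waves]{On analytic branches of 3D steady gravity waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Doubly periodic steady water waves without surface tension pose a small divisor problem, and the known existence theorems produce them on Cantor sets of parameters. We show that they also come in real analytic branches, both above a flat bottom and in deep water. The branches bifurcate from a dense set of wave vectors, and the Stokes expansion converges along each of them. The wavelength is allowed to vary with the amplitude, so that one invariant of the wave stays equal to a fixed rational number. The divisors are then bounded away from zero. The proof rests on a fixed point formulation of the Dirichlet-Neumann operator for complex parametrized surfaces.
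\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{The steady gravity waves system}
We consider an incompressible, inviscid and irrotational fluid that occupies the region
\[
\Omega=\{(x,y):\ x\in\R^2,\ -\mathfrak d<y<h(x)\},\qquad \mathfrak d\in\{1,\infty\}.
\]
Gravity is normalized to $1$ and there is no surface tension. Every finite depth can be scaled to $\mathfrak d=1$.

For periodic functions $h$ and $\psi$, let $\phi$ be the periodic harmonic function in $\Omega$ that equals $\psi$ on the surface, with $\p_y\phi=0$ on the bottom if $\mathfrak d=1$, and with finite Dirichlet integral over a period cell if $\mathfrak d=\infty$. The Dirichlet-Neumann operator is $G(h)\psi=(\p_y\phi-\nabla h\cdot\nabla_x\phi)|_{y=h}$. A wave that travels with speed $c$ in the $x_1$ direction solves
\be\label{steady}
\left\{\begin{array}{l}
G(h)\psi+c\,\p_{x_1}h=0,\\[4pt]
-c\,\p_{x_1}\psi+h+\dfrac12|\nabla\psi|^2-\dfrac{(G(h)\psi+\nabla h\cdot\nabla\psi)^2}{2(1+|\nabla h|^2)}=0.
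\end{array}\right.
\ee
The operator $G(0)$ has the symbol
\[
G_0(\xi)=|\xi|\tanh|\xi|\quad(\mathfrak d=1),\qquad G_0(\xi)=|\xi|\quad(\mathfrak d=\infty).
\]
If $k=(k_1,k_2)\in(0,\infty)^2$ and $c^2k_1^2=G_0(k)$, then the linearized system has the short-crested solution $h=\cos(k_1x_1)\cos(k_2x_2)$.

\subsection{Motivation and the main result}
For a two-dimensional fluid, the linear wave is the first term of a power series in the amplitude, and this series converges. This is the theorem of Levi-Civita \cite{LC} in deep water and of Struik \cite{St} in finite depth. In three dimensions the formal series goes back to Fuchs \cite{Fu}. Its coefficients are obtained by dividing by the numbers
\be\label{divisors}
G_0(nk_1,mk_2)-n^2G_0(k),\qquad n\geq1,\ m\geq0,
\ee
and for typical $k$ these numbers accumulate at zero. Two basic questions have, as far as we know, remained open. Does (\ref{steady}) have any continuous branch of genuinely three-dimensional doubly periodic solutions? Can a Stokes expansion of such waves converge?

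We answer both questions affirmatively.

\begin{definition}\label{adm}
A vector $k\in(0,\infty)^2$ is \emph{admissible} if $\nu:=k_2/G_0(k)$ is a rational number $p/q$, written in lowest terms, and
\begin{enumerate}
\item[(i)] the numbers (\ref{divisors}) are nonzero for $(n,m)\neq(1,1)$;
\item[(ii)] $\kappa:=k_1^2/(2G_0(k)^2)$ does not belong to $q^{-1}\Z$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{main}
Let $\mathfrak d\in\{1,\infty\}$ and let $k^0$ be admissible. There exist $\rho>0$ and bounded holomorphic functions
\[
k_1(\epsilon,k_2),\quad c(\epsilon,k_2),\quad \mathfrak h(\theta;\epsilon,k_2),\quad \Psi(\theta;\epsilon,k_2)
\]
on the set $|\epsilon|<\rho$, $|k_2-k_2^0|<\rho$, $|\mathrm{Im}\,\theta|<\rho$, with the following properties. They are real for real arguments and $2\pi$-periodic in $\theta_1$ and $\theta_2$. For all real $(\epsilon,k_2)$ in this set,
\[
h(x)=\mathfrak h(k_1x_1,k_2x_2;\epsilon,k_2),\qquad \psi(x)=\Psi(k_1x_1,k_2x_2;\epsilon,k_2)
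\]
solve \textup{(\ref{steady})} with the speed $c$. We have $k_1(0,k_2^0)=k_1^0$, and $c^2k_1^2=G_0(k)$ at $\epsilon=0$. Moreover,
\be\label{leading}
\mathfrak h=\epsilon\,ck_1\cos\theta_1\cos\theta_2+O(\epsilon^2),\qquad \Psi=\epsilon\sin\theta_1\cos\theta_2+O(\epsilon^2).
\ee
In particular, the expansions of $\mathfrak h$, $\Psi$, $c$ and $k_1$ in powers of $\epsilon$ converge for $|\epsilon|<\rho$, uniformly in $\theta$.
\end{theorem}

The hypothesis holds on a dense set.

\begin{proposition}\label{dense}
\begin{enumerate}
\item[(a)] Let $\mathfrak d=\infty$. If $k_2/|k|=p/q$ with $q$ prime and $0<p<q$, then $k$ is admissible.
\item[(b)] Let $\mathfrak d=1$. There is a countable set $\mathcal E$ such that $k$ is admissible whenever $k_2\notin\mathcal E$ and $k_2/G_0(k)$ is rational.
\end{enumerate}
In both cases the admissible vectors are dense in $(0,\infty)^2$.
\end{proposition}

For example, in deep water an analytic branch bifurcates from two equal wave trains that make angles of $\pm30^\circ$ with the direction of travel.

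\begin{remark}
The surface is even in $x_1$ and $x_2$, and $\psi$ is odd in $x_1$ and even in $x_2$. For fixed $k_2$ we therefore obtain a branch of waves in a channel of fixed width $\pi/k_2$.
\end{remark}

\begin{remark}
It is essential that $k_1$ may depend on $\epsilon$. We make no claim about branches with both periods fixed, or about branches issuing from vectors that are not admissible. The radius $\rho$ is not uniform in $k^0$.
\end{remark}

\subsection{Previous results}
With surface tension the problem is elliptic and there are no small divisors. Doubly periodic waves were constructed in that case by Reeder-Shinbrot \cite{RS} and Craig-Nicholls \cite{CN}, and analytic dependence on the amplitude was studied by Nicholls-Reitich \cite{NR}. For recent developments, which also require surface tension, see Barbieri-Berti-Mazzucchelli \cite{BBM} and Hilder-To-Wahl\'en \cite{HTW}.

For pure gravity waves, Roberts \cite{Ro} computed the series to high order. He argued that dense resonances make it divergent when the angle is held fixed. The closest work to ours is that of Iooss-Plotnikov \cite{IP1,IP2}, who proved the existence of symmetric and asymmetric doubly periodic waves in deep water by a Nash-Moser method. Their solutions have Sobolev regularity, and the parameters are restricted to a Cantor-like set of asymptotically full measure. Alazard-M\'etivier \cite{AM} proved that sufficiently smooth symmetric waves are $C^\infty$ under a Diophantine condition. In finite depth, Feola-Montalto-Terracina \cite{FMT} constructed quasi-periodic traveling waves by a KAM scheme, again after excluding parameters. These results do not give a connected family of solutions. Fully localized steady gravity waves were recently ruled out by Lokharu-Nilsson \cite{LN}.

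\subsection{Main ideas and the outline of this paper}
The starting point is the following observation. For large $m$, after division by $G_0(k)$, the numbers (\ref{divisors}) that are closest to zero behave like
\[
\nu m-n^2+\kappa .
\]
If $\nu=p/q$ and $\kappa\notin q^{-1}\Z$, they stay away from zero. This gap survives a small bounded perturbation of the operator. It does not survive a change of $\nu$, however small, and the linearization at a wave of positive amplitude has its own value of $\nu$. We therefore prescribe this value as an additional equation, and we use $c$ and $k_1$ to satisfy this equation together with the bifurcation equation.

To use the gap, we must know the Dirichlet-Neumann operator up to a remainder that is bounded and small at \emph{all} frequencies. Here we follow Wang \cite{Wang}. He flattens the fluid domain and writes the gradient of the potential as the solution of a fixed point problem around the flat strip. He then splits $G(h)$ into the exact flat operator, the deviation of the principal symbol from its flat value, and a remainder that vanishes with $h$. We carry out this program in exponentially weighted Wiener algebras. In that setting it also applies to complex surfaces, which leads to the holomorphic dependence on $\epsilon$.

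The linearized operator has the expected form only in coordinates adapted to the streamlines. We treat these coordinates as further unknowns. No composition of functions then occurs, and a Newton iteration in complex strips converges.

Several ingredients come from earlier work. The reduction of the linearized operator to constant leading coefficients, and the invariant $\nu$, appear in \cite{IP1,AM}, which build on Plotnikov-Toland \cite{PT}. The linearization in terms of the good unknown is due to Lannes \cite{La}. Adjusting parameters to freeze an arithmetic invariant is the method of Moser \cite{Mo}, and the iteration with an approximate inverse is that of Zehnder \cite{Ze}. Rational frequency ratios were used to avoid small divisors for the wave equation by Rabinowitz \cite{Ra}.

\medskip
\noindent\textbf{Outline:}\quad Section \ref{prelim} introduces the function spaces and bounds the divisors. Section \ref{DN} treats the Dirichlet-Neumann operator. In section \ref{linear} we set up the extended system and construct an approximate inverse of its linearization. Theorem \ref{main} is proved in section \ref{newton}, and Proposition \ref{dense} in the appendix.

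\section{Preliminary}\label{prelim}

\subsection{Notations}
We fix an admissible $k^0$ and set
\[
\nu=\frac{k_2^0}{G_0(k^0)},\qquad c^0=\frac{\sqrt{G_0(k^0)}}{k_1^0},\qquad J_0=\frac1{k_1^0k_2^0},\qquad k^0\xi=(k_1^0\xi_1,k_2^0\xi_2).
\]
The number $\nu$ never changes below. We write $\theta\in\T^2=(\R/2\pi\Z)^2$, $\p_i=\p_{\theta_i}$, and $e_\xi=e^{i\xi\cdot\theta}$ for $\xi\in\Z^2$. The dot product is bilinear, also for complex vectors.

For $\sigma\in[1/2,1]$ and $j\geq0$, let $\W^j_\sigma$ be the Banach algebra of complex functions on $\T^2$ with the norm
\[
\|f\|_{\sigma,j}=\sum_{\xi\in\Z^2}(1+|\xi|)^je^{\sigma|\xi|}|\widehat f(\xi)|.
\]
We use the same notation for vector valued functions. Implicit constants may depend on $k^0$ and $j$, but never on $\sigma$ or on a frequency. For $\sigma'<\sigma$ we have
\be\label{cauchy}
\|f\|_{\sigma',j+l}\lesssim_l(\sigma-\sigma')^{-l}\|f\|_{\sigma,j}.
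\ee

The parity classes are denoted by EE, EO, OE and OO. The first letter says whether a function is even or odd in $\theta_1$, and the second refers to $\theta_2$. The operator $\p_i^{-1}$ is the multiplier $(i\xi_i)^{-1}$, where the first $i$ is the imaginary unit. It is bounded on functions of mean zero in $\theta_i$. The projection on the four frequencies $(\pm1,\pm1)$ is denoted by $P_0$. A map is called \emph{real} if it commutes with complex conjugation.

\subsection{Two elementary estimates}

\begin{lemma}\label{elem}
\begin{enumerate}
\item[(a)] Let $F$ be holomorphic, with $|F|\leq1$, on the polydisc of radius $r$ about $0$ in $\C^n$. If $\|f_i\|_{\sigma,j}\leq\delta\leq r/2$ for $1\leq i\leq n$, then $\|F(f)-F(0)\|_{\sigma,j}\lesssim_n\delta/r$, and $F(f)$ depends holomorphically on $f$.
\item[(b)] Suppose that $Re_\xi=r_\xi e_\xi$, with $\|r_\xi\|_{\sigma,j}\leq\delta$ for all $\xi$. Then $R$ has norm at most $\delta$ on $\W^j_\sigma$.
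\end{enumerate}
\end{lemma}
\begin{proof}
For (a), sum the Taylor series of $F$ in the algebra, using the Cauchy inequalities. For (b), note that $\|Re_\xi\|_{\sigma,j}\leq\delta\|e_\xi\|_{\sigma,j}$ and that the norm is a weighted $\ell^1$ norm.
\end{proof}

\subsection{The divisors}
For $\xi\in\Z^2$ with $\xi_1\neq0$, define
\be\label{dw}
d(\xi)=\frac{G_0(k^0\xi)}{G_0(k^0)}-\xi_1^2,\qquad \tilde d(\xi)=d(\xi)+\frac{\mathbf 1_{\{|\xi_1|=|\xi_2|=1\}}}{G_0(k^0)},\qquad w(\xi)=1+\frac{\xi_1^2}{|\xi|}.
\ee

\begin{lemma}\label{gap}
We have $|\tilde d(\xi)|\gtrsim w(\xi)$ for all $\xi\in\Z^2$ with $\xi_1\neq0$.
\end{lemma}
\begin{proof}
If $\xi_1^2\geq C|\xi|$ with $C$ large, then $|\tilde d|\geq\xi_1^2/2\gtrsim w$. Otherwise $w\lesssim1$, so it suffices to prove that $\inf|\tilde d|>0$. By Definition \ref{adm}(i), $\tilde d$ has no zeros. Suppose that $d(\xi)\to0$ along a sequence with $|\xi|\to\infty$. Then $\xi_1^2=O(|\xi|)$, hence $\xi_1/\xi_2\to0$ and $\xi_1^2/|\xi_2|\to\nu$. Therefore
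\[
G_0(k^0\xi)=|k^0\xi|+o(1)=k_2^0|\xi_2|+\frac{(k_1^0)^2\nu}{2k_2^0}+o(1),
\]
which means that $d(\xi)=\nu|\xi_2|-\xi_1^2+\kappa+o(1)$. Since $\nu|\xi_2|-\xi_1^2\in q^{-1}\Z$, this contradicts Definition \ref{adm}(ii).
\end{proof}

\section{Dirichlet-Neumann operator}\label{DN}

The goal of this section is to define the Dirichlet-Neumann operator of a complex parametrized surface, and to compute its symbol up to a small bounded error.

\subsection{Formulation in a fixed strip}
We parametrize the surface by
\be\label{param}
Z(\theta)=(X(\theta),\eta(\theta)),\qquad X(\theta)=(\theta_1/k_1,\theta_2/k_2)+X^\sharp(\theta),
\ee
where $X^\sharp$ and $\eta$ are small and periodic, and $k$ is close to $k^0$. We write $Z_i=\p_iZ$ and $J=\det DX$. For real data, $X$ is a diffeomorphism of $\R^2$ and the surface is the graph of $h=\eta\circ X^{-1}$.

Let $I=(-\mathfrak d,0)$. For $z\in I$ set
\[
\mathcal Z(\theta,z)=\big(X,\ \eta+(1+\eta)z\big)\quad(\mathfrak d=1),\qquad \mathcal Z(\theta,z)=\big(X,\ \eta+z\big)\quad(\mathfrak d=\infty).
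\]
The Laplace equation becomes $\nabla_{\theta,z}\cdot(\bA\nabla_{\theta,z}\varphi)=0$, where
\[
\bA=\det(D\mathcal Z)\,(D\mathcal Z)^{-1}(D\mathcal Z)^{-T}=\bA_0+\bB,\qquad \bA_0=J_0\,\mathrm{diag}\big((k_1^0)^2,(k_2^0)^2,1\big).
\]
Here $\bB=\bB^0+z\bB^1+z^2\bB^2$, with $\bB^1=\bB^2=0$ if $\mathfrak d=\infty$. The symmetric matrices $\bB^l$ are holomorphic functions of $(k,DX^\sharp,\eta,\nabla\eta)$ that vanish at $(k^0,0,0,0)$. We set $\|\bB\|_{\sigma,j}=\sum_l\|\bB^l\|_{\sigma,j}$.

For real data, define $\bG f=J\,(G(h)\psi)\circ X$, where $\psi=f\circ X^{-1}$. If $\varphi$ is the potential in the strip, with $\varphi|_{z=0}=f$, then Green's formula gives
\be\label{weak}
\int_{\T^2\times I}\overline{\nabla\chi}\cdot\bA\nabla\varphi=\int_{\T^2}\overline{\chi}|_{z=0}\ \bG f
\ee
for every $\chi$ with square integrable gradient.

\subsection{A fixed point formulation}
On the Fourier side, the gradient acts on functions of $z$ by $D_\xi\chi=(i\xi\chi,\chi')$. We need two operators of the flat problem.

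The first is the gradient of the flat extension, $E(\xi)=D_\xi\chi_\xi\in L^2(I)^3$, where
\[
\chi_\xi(z)=\frac{\cosh((1+z)|k^0\xi|)}{\cosh|k^0\xi|}\quad(\mathfrak d=1),\qquad \chi_\xi(z)=e^{z|k^0\xi|}\quad(\mathfrak d=\infty).
\]
The second acts on $F\in L^2(I)^3$ by $\Pi(\xi)F=D_\xi\chi$. Here $\chi(0)=0$, and
\be\label{Pi}
\int_I\overline{D_\xi\tilde\chi}\cdot\bA_0D_\xi\chi=\int_I\overline{D_\xi\tilde\chi}\cdot F\qquad\text{whenever }\tilde\chi(0)=0,\ D_\xi\tilde\chi\in L^2 .
\ee

\begin{lemma}\label{flat}
We have $\|\Pi(\xi)\|\lesssim1$ and $\|E(\xi)\|\lesssim|\xi|^{1/2}$ for $\xi\in\Z^2$. If $\xi\neq0$ and $\ell\in\Z^2$, then
\be\label{lip}
\|\Pi(\xi+\ell)-\Pi(\xi)\|\lesssim|\ell|\,|\xi|^{-1},\qquad \|E(\xi+\ell)-E(\xi)\|\lesssim|\ell|\,|\xi|^{-1/2}.
\ee
\end{lemma}
\begin{proof}
The first two bounds follow from the Lax-Milgram lemma and from the formula for $\chi_\xi$. They imply (\ref{lip}) when $|\ell|\geq|\xi|/2$.

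Now let $\xi\in\R^2$ with $|\xi|\geq1/2$. The formula gives $\|\p_\xi E\|\lesssim|\xi|^{-1/2}$. We also have $\|(\p_\xi D_\xi)\chi\|\lesssim\|\chi\|\leq|\xi|^{-1}\|D_\xi\chi\|$. Hence, differentiating (\ref{Pi}), we get $\|\p_\xi\Pi\|\lesssim|\xi|^{-1}$. For $|\ell|<|\xi|/2$, integrate these bounds along the segment from $\xi$ to $\xi+\ell$.
\end{proof}

We regard $E$ and $\Pi$ as Fourier multipliers in $\theta$, and we let $E^*$ be the multiplier $F\mapsto\int_I\overline{E(\xi)}\cdot F\,dz$. Put $W=\nabla_{\theta,z}\varphi$. Using (\ref{weak}) for functions $\chi$ that vanish at $z=0$, we obtain the fixed point equation
\be\label{fixed}
W=Ef-\Pi\,\bB W .
\ee
Using (\ref{weak}) for flat extensions $\chi$, we then obtain
\be\label{formula}
\bG=g_0(D)+E^*\,\bB\,(1+\Pi\bB)^{-1}E,\qquad g_0(\xi):=J_0G_0(k^0\xi).
\ee
We take (\ref{formula}) as the definition of $\bG$ for complex data.

\begin{lemma}\label{holo}
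Let $j\geq0$. For $\|\bB\|_{\sigma,j+1}$ small, independently of $\sigma$, the map $\bB\mapsto\bG$ is real, bounded and holomorphic, with values in the bounded operators from $\W^{j+1}_\sigma$ to $\W^j_\sigma$.
\end{lemma}
\begin{proof}
Let $\W^s_\sigma(L^2)$ be the space $\W^s_\sigma$ with Fourier coefficients in $L^2(I)^3$. By Lemma \ref{flat}, the maps
\[
E:\W^{j+1}_\sigma\to\W^{j+1/2}_\sigma(L^2),\qquad E^*:\W^{j+1/2}_\sigma(L^2)\to\W^j_\sigma
\]
are bounded. On $\W^{j+1/2}_\sigma(L^2)$, the operator $\Pi$ is bounded and $\bB$ has norm $\lesssim\|\bB\|_{\sigma,j+1}$. So the Neumann series in (\ref{formula}) converges.
\end{proof}

\subsection{The symbol of the Dirichlet-Neumann operator}
Define
\be\label{Lambda}
\Lambda(\theta,\xi)=\big((\xi_1Z_2-\xi_2Z_1)\cdot(\xi_1Z_2-\xi_2Z_1)\big)^{1/2},\qquad \Lambda_0(\xi)=J_0|k^0\xi|,
\ee
with the principal square root. Thus $\Lambda=\Lambda_0$ for the flat surface with $k=k^0$.

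\begin{proposition}\label{symbol}
Let $j\geq0$, and suppose that $\delta:=\|\bB\|_{\sigma,j+2}$ is small. Then $\bG e_\xi=g(\cdot,\xi)e_\xi$, where
\[
g(\theta,\xi)=g_0(\xi)+\Lambda(\theta,\xi)-\Lambda_0(\xi)+r(\theta,\xi),\qquad \sup_{\xi\in\Z^2}\|r(\cdot,\xi)\|_{\sigma,j}\lesssim\delta .
\]
\end{proposition}
\begin{proof}
For $\xi=0$ all terms vanish. Let $\xi\neq0$.

\emph{Step 1: freezing the horizontal variable.} By (\ref{formula}),
\[
g(\cdot,\xi)=g_0(\xi)+E^*(\xi+D)\bB W,\qquad W=(1+\Pi(\xi+D)\bB)^{-1}E(\xi).
\]
Define also
\[
\Gamma(\cdot,\xi)=g_0(\xi)+E^*(\xi)\bB W^\flat,\qquad W^\flat=(1+\Pi(\xi)\bB)^{-1}E(\xi).
\]
Then $\|W^\flat\|_{\sigma,j+2}\lesssim|\xi|^{1/2}$, and
\[
W-W^\flat=-(1+\Pi(\xi+D)\bB)^{-1}\big(\Pi(\xi+D)-\Pi(\xi)\big)\bB W^\flat .
\]
By (\ref{lip}), $\|W-W^\flat\|_{\sigma,j+1}\lesssim\delta|\xi|^{-1/2}$. Next,
\[
g-\Gamma=E^*(\xi+D)\bB(W-W^\flat)+\big(E^*(\xi+D)-E^*(\xi)\big)\bB W^\flat .
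\]
Using $\|E(\xi+\ell)\|\lesssim|\xi|^{1/2}(1+|\ell|)$ and (\ref{lip}) again, we obtain $\|g-\Gamma\|_{\sigma,j}\lesssim\delta$.

\emph{Step 2: the frozen problem.} The value $\Gamma(\theta,\xi)$ is a holomorphic function $\Gamma_\xi$ of the finitely many entries of $\bB^0(\theta),\bB^1(\theta),\bB^2(\theta)$. In this step, we let these entries be arbitrary numbers in a small fixed polydisc. The form
\[
\mathfrak a(\tilde\chi,\chi)=\int_I\overline{D_\xi\tilde\chi}\cdot\bA(z)D_\xi\chi\,dz
\]
is then coercive. The computation that gave (\ref{formula}) shows that there is $\chi$ with $\chi(0)=1$ and $\mathfrak a(\tilde\chi,\chi)=\Gamma_\xi\overline{\tilde\chi(0)}$ for all $\tilde\chi$.

Let $(A_{il})=\bA(0)$, and set $A'=A_{31}\xi_1+A_{32}\xi_2$. Define
\[
\Lambda_\xi=\Big(A_{33}\sum_{i,l\leq2}A_{il}\xi_i\xi_l-A'^2\Big)^{1/2},\qquad \lambda=\frac{\Lambda_\xi-iA'}{A_{33}},\qquad \chi_0=e^{\lambda z}.
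\]
Then $\mathrm{Re}\,\lambda\gtrsim|\xi|$ and $(i\xi,\lambda)\cdot\bA(0)(i\xi,\lambda)=0$. The third component of $\bA(0)(i\xi,\lambda)$ is $\Lambda_\xi$. We integrate by parts with $\bA(0)$ in place of $\bA(z)$. This produces $\Lambda_\xi\overline{\tilde\chi(0)}$ and, if $\mathfrak d=1$, the bottom term $-\Lambda_\xi e^{-\lambda}\overline{\tilde\chi(-1)}$. Since $\|(\bA(z)-\bA(0))D_\xi\chi_0\|\lesssim|\xi|^{-1/2}$, it follows that
\[
\big|\mathfrak a(\tilde\chi,\chi_0)-\Lambda_\xi\overline{\tilde\chi(0)}\big|\lesssim|\xi|^{-1/2}\|D_\xi\tilde\chi\| .
\]
The choice $\tilde\chi=\chi-\chi_0$ gives $\|D_\xi(\chi-\chi_0)\|\lesssim|\xi|^{-1/2}$. The choice $\tilde\chi=e^{|\xi|z}$ then gives $|\Gamma_\xi-\Lambda_\xi|\lesssim1$.

\emph{Step 3: conclusion.} The function $\Gamma_\xi-\Lambda_\xi$ is holomorphic on the polydisc and bounded uniformly in $\xi$. At the origin it equals $g_0(\xi)-\Lambda_0(\xi)$. By Lemma \ref{elem}(a), its value at $\bB(\theta)$ differs from this constant by $O(\delta)$ in $\W^j_\sigma$.

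It remains to identify $\Lambda_\xi$. The cofactor matrix of $\bA$ is $(D\mathcal Z)^TD\mathcal Z$. So, at $z=0$, the coefficients of $\xi_1^2$, $2\xi_1\xi_2$ and $\xi_2^2$ in $\Lambda_\xi^2$ are $Z_2\cdot Z_2$, $-Z_1\cdot Z_2$ and $Z_1\cdot Z_1$. Hence $\Lambda_\xi=\Lambda(\theta,\xi)$.
\end{proof}

\section{Linearization and reduction of the system}\label{linear}

\subsection{The extended system}
Let $S(x)=\sin(k_1x_1)\cos(k_2x_2)$, and let $\langle\psi\rangle$ be four times the mean value of $\psi S$ over a period cell. Thus $\langle S\rangle=1$. Define
\[
B=\frac{G(h)\psi+\nabla h\cdot\nabla\psi}{1+|\nabla h|^2},\qquad U=\nabla\psi-B\nabla h-(c,0),\qquad a=1+U\cdot\nabla B .
\]
Here $U$ is the horizontal velocity at the surface in the moving frame, and $a$ is the Taylor coefficient. We modify (\ref{steady}) by a term of rank one:
\begin{align*}
F_1&=G(h)\psi+c\,\p_{x_1}h+(\langle\psi\rangle-\epsilon)S,\\
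F_2&=-c\,\p_{x_1}\psi+h+\tfrac12|\nabla\psi|^2-\tfrac12(1+|\nabla h|^2)B^2 .
\end{align*}
A zero of $(F_1,F_2)$ with $\langle\psi\rangle=\epsilon$ solves (\ref{steady}).

The parameters are $(\epsilon,k)$, and the unknown is
\[
u=(X_1^\sharp,X_2^\sharp,\eta,f,c)\in\mathrm{OE}\times\mathrm{EO}\times\mathrm{EE}\times\mathrm{OE}\times\C,
\]
with $\eta=h\circ X$ and $f=\psi\circ X$. We put $u^0=(0,0,0,0,c^0)$. From now on $B$, $a$ and $S$ also denote the compositions of these functions with $X$. Define
\be\label{coeff}
(v,v_\perp)=(DX)^{-1}(U\circ X),\qquad \varrho=\frac{(Z_1\cdot Z_1)^{1/2}}{\nu},\qquad b=\frac{Z_1\cdot Z_2}{Z_1\cdot Z_1}.
\ee
The extended system is $\A(u;\epsilon,k)=0$, where
\be\label{ext}
\A_1=F_1\circ X,\qquad \A_2=F_2\circ X,\qquad \A_3=\frac{v_\perp}{v},\qquad \A_4=\log\frac{a\varrho}{Jv^2}.
\ee
The third equation says that the curves $\theta_2=\mathrm{const}$ are streamlines. The fourth makes the ratio of the two leading coefficients of the linearized operator equal to $\nu$.

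All these quantities can be computed without inverting $X$. We replace $\nabla_x$ by $(DX)^{-T}\nabla_\theta$, $G(h)\psi$ by $J^{-1}\bG f$, and $dx$ by $J\,d\theta$. Also $S=\sin(\theta_1+k_1X_1^\sharp)\cos(\theta_2+k_2X_2^\sharp)$. The resulting formulas define $\A$ for complex data. For $u=(0,0,0,0,c)$ we have $v=-ck_1$ and
\be\label{flatstate}
\A=\Big(-\epsilon S,\ 0,\ 0,\ \log\frac{k_2}{\nu c^2k_1^2}\Big).
\ee
In particular, $\A(u^0;0,k^0)=0$.

\begin{lemma}\label{Aholo}
There is $\delta_0>0$ such that the following holds for $4\leq N\leq20$ and $\sigma\in[1/2,1]$. On the set
\[
\|u-u^0\|_{\sigma,N}+|\epsilon|+|k-k^0|<\delta_0,
\]
the functions $\A$, $B$, $v$, $a$, $J$, $\varrho$ and $b$ are real holomorphic maps into $\W^{N-3}_\sigma$, bounded independently of $\sigma$. Moreover, $\A\in\mathrm{OE}\times\mathrm{EE}\times\mathrm{OO}\times\mathrm{EE}$.
\end{lemma}
\begin{proof}
We have $\bB\in\W^{N-1}_\sigma$, so $\bG f\in\W^{N-2}_\sigma$ by Lemma \ref{holo}. Hence $B,v,v_\perp\in\W_\sigma^{N-2}$ and $a\in\W^{N-3}_\sigma$. The remaining operations are covered by Lemma \ref{elem}(a). The operator $\bG$ commutes with both reflections $\theta_i\mapsto-\theta_i$. Therefore $B$ is OE, while $v,a,J,\varrho$ are EE and $v_\perp,b$ are OO.
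\end{proof}

For the rest of this section, we assume that
\be\label{small}
\delta:=\|u-u^0\|_{\sigma,20}+|\epsilon|+|k-k^0|
\ee
is sufficiently small. The functions in Lemma \ref{Aholo} then differ by $O(\delta)$ in $\W^{17}_\sigma$ from their values at $(u^0;0,k^0)$.

\subsection{Linearization}
We write a variation $\dot u$ of $u$ in the form
\be\label{good}
\dot X^\sharp=(DX)Y,\qquad \dot\eta=\zeta+Y\cdot\nabla\eta,\qquad \dot f=\omega+B\zeta+Y\cdot\nabla f,
\ee
where $\mathbf y=(Y_1,Y_2,\zeta,\omega,\dot c)\in\mathrm{OE}\times\mathrm{EO}\times\mathrm{EE}\times\mathrm{OE}\times\C$. The field $Y$ changes the parametrization, and $\omega$ is the good unknown.

Let $\dot\A=D_u\A\,\dot u$. For $i=3,4$, let $T_i(\zeta,\omega)$ be the value of $\dot\A_i$ when $Y=0$ and $\dot c=0$. By Lemma \ref{Aholo}, $T_i$ is bounded from $\W^8_\sigma$ to $\W^5_\sigma$.

\begin{lemma}\label{lin}
We have
\[
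\big(J\dot\A_1,\ \dot\A_2+B\dot\A_1,\ \dot\A_3,\ \dot\A_4\big)=(\mathcal M+\mathcal K+\mathcal Q)\mathbf y,
\]
where
\be\label{model}
\mathcal M\mathbf y=\begin{pmatrix}
\bG\omega-\p_1(Jv\zeta)+J_0P_0\omega\\
v\p_1\omega+Jv^2\varrho^{-1}\zeta\\
-\p_1Y_2+T_3(\zeta,\omega)\\
2\p_1Y_1-\p_2Y_2+b\p_1Y_2+T_4(\zeta,\omega)-2\dot c/c^0
\end{pmatrix}.
\ee
The operators $\mathcal K$ and $\mathcal Q$ satisfy
\be\label{KQ}
\|\mathcal K\mathbf y\|_{\sigma,10}\lesssim\delta\|\mathbf y\|_{\sigma,4},\qquad \|\mathcal Q\mathbf y\|_{\sigma,0}\lesssim\|\A\|_{\sigma,1}\|\mathbf y\|_{\sigma,4}.
\ee
\end{lemma}
\begin{proof}
All identities below are holomorphic in $(u,\epsilon,k)$ and complex linear in $\mathbf y$. It is therefore enough to check them for real data.

Suppose first that $Y=0$ and $\dot c=0$. Let $\dot h=\zeta\circ X^{-1}$, $\dot\psi=\dot f\circ X^{-1}$ and $\omega'=\dot\psi-B\dot h$, where $B$ is for the moment a function of $x$. The variation of $\phi$ at a fixed point of space is harmonic with trace $\omega'$. Differentiating Green's formula, we obtain the shape derivative of \cite{La}: the variation of $G(h)\psi+c\p_{x_1}h$ is
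\[
\Theta:=G(h)\omega'-\dv(U\dot h).
\]
Hence $\dot F_1=\Theta+\langle\dot\psi\rangle S$, and a direct computation gives
\[
\dot F_2=U\cdot\nabla\dot\psi-BU\cdot\nabla\dot h+\dot h-B\Theta=U\cdot\nabla\omega'+a\dot h-B\Theta .
\]
We compose with $X$, and write $\langle\omega+B\zeta\rangle$ for $\langle\dot\psi\rangle$. This gives
\begin{align*}
J\dot\A_1&=\bG\omega-\p_1(Jv\zeta)-\p_2(Jv\A_3\zeta)+\langle\omega+B\zeta\rangle JS,\\
\dot\A_2+B\dot\A_1&=v\p_1\omega+v\A_3\p_2\omega+e^{\A_4}Jv^2\varrho^{-1}\zeta+\langle\omega+B\zeta\rangle BS .
\end{align*}

Suppose next that only $Y$ is nonzero. This is the derivative at $t=0$ of the reparametrization $\theta\mapsto\theta+tY$, which leaves $h$ and $\psi$ unchanged. So each of $\A_1$, $\A_2$ and $a$ varies by its derivative along $Y$. With $\mathbf v=(v,v_\perp)$, we also have
\begin{gather*}
\dot{\mathbf v}=Y\cdot\nabla\mathbf v-\mathbf v\cdot\nabla Y,\qquad \dot J=Y\cdot\nabla J+J\dv Y,\\
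\dot\varrho=Y\cdot\nabla\varrho+\varrho(\p_1Y_1+b\p_1Y_2).
\end{gather*}
It follows that
\begin{align*}
\dot\A_3&=-\p_1Y_2+Y\cdot\nabla\A_3-\A_3\p_2Y_2+\A_3(\p_1+\A_3\p_2)Y_1,\\
\dot\A_4&=2\p_1Y_1-\p_2Y_2+b\p_1Y_2+Y\cdot\nabla\A_4+2\A_3\p_2Y_1 .
\end{align*}

Finally, a variation of $c$ alone contributes $\dot c\,\p_c\A$. We add the three contributions and set
\begin{align*}
\mathcal K\mathbf y={}&\langle\omega+B\zeta\rangle(JS,BS,0,0)-(J_0P_0\omega,0,0,0)\\
&+\dot c\,\big(J\p_c\A_1,\ \p_c\A_2+B\p_c\A_1,\ \p_c\A_3,\ \p_c\A_4+2/c^0\big).
\end{align*}
This operator is bounded from $\W^4_\sigma$ to $\W^{10}_\sigma$, and it is holomorphic in $(u,\epsilon,k)$. It vanishes at $(u^0;0,k^0)$, by (\ref{flatstate}) and because $\langle\omega\rangle S=P_0\omega$ there. This proves the first bound in (\ref{KQ}).

The terms that belong to neither $\mathcal M$ nor $\mathcal K$ form $\mathcal Q$. Each of them contains a factor $\nabla\A$, $\A_3$ or $e^{\A_4}-1$, and at most one derivative of $\mathbf y$. This proves the second bound.
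\end{proof}

\subsection{Inversion of the reduced operator}
Eliminating $\zeta$ from the first two rows of (\ref{model}) leads to the operator
\[
\mathcal L\omega=\p_1(\varrho\,\p_1\omega)+\bG\omega+J_0P_0\omega .
\]
The next proposition is the point where the choice of $\nu$ removes the small divisors.

\begin{proposition}\label{inverse}
On the OE functions in $\W^9_\sigma$, the operator $\mathcal L$ has a right inverse of norm $\lesssim1$. This right inverse is real and depends holomorphically on $(u,k)$.
\end{proposition}
\begin{proof}
In this proof $\xi_1\neq0$, and $O(\cdot)$ refers to the norm of $\W^9_\sigma$. The flat value of $\varrho$ is $\varrho_0=1/(\nu k_1^0)$. Since $J_0/\varrho_0=1/G_0(k^0)$, we have
\be\label{dflat}
d(\xi)=g_0(\xi)/\varrho_0-\xi_1^2 .
\ee

\emph{Step 1: expansion of the symbol.} Let $\tilde b=(Z_2\cdot Z_2)/(Z_1\cdot Z_1)$, and let $\tilde b_0>0$ be its flat value. By (\ref{Lambda}) and (\ref{coeff}),
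\[
\Lambda/\varrho=\nu\big(\xi_2^2-2b\xi_1\xi_2+\tilde b\xi_1^2\big)^{1/2},\qquad \Lambda_0/\varrho_0=\nu\big(\xi_2^2+\tilde b_0\xi_1^2\big)^{1/2},
\]
with the same constant $\nu$ in both formulas. With the convention $\sgn0=0$, consider the function
\[
(b,\tilde b)\longmapsto\frac{|\xi|}{\xi_1^2}\Big[\big(\xi_2^2-2b\xi_1\xi_2+\tilde b\xi_1^2\big)^{1/2}-|\xi_2|+b\xi_1\sgn\xi_2\Big].
\]
It is holomorphic on a fixed polydisc about $(0,\tilde b_0)$, and it is bounded there uniformly in $\xi$. Indeed, this is clear if $|\xi_1|\gtrsim|\xi_2|$, and it follows from Taylor's formula in $\xi_1/\xi_2$ otherwise. Lemma \ref{elem}(a) therefore gives
\[
\Lambda/\varrho=\Lambda_0/\varrho_0-\nu b\,\xi_1\sgn\xi_2+O(\delta\,\xi_1^2/|\xi|).
\]
Since $g_0-\Lambda_0$ is bounded, Proposition \ref{symbol} implies that
\be\label{gexp}
g(\cdot,\xi)/\varrho=g_0(\xi)/\varrho_0-\nu b\,\xi_1\sgn\xi_2+O(\delta w(\xi)).
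\ee

\emph{Step 2: removal of the terms linear in $\xi_1$.} The function $b$ is OO, so $\gamma=-\frac\nu2\p_1^{-1}b$ is well defined and EO. Define an operator $M$ by
\[
Me_\xi=\mathfrak m_\xi e_\xi,\qquad \mathfrak m_\xi=(\varrho_0/\varrho)^{1/2}e^{i\gamma\sgn\xi_2}.
\]
It is real and commutes with both reflections. Moreover, $\|\mathfrak m_\xi-1\|_{\sigma,11}\lesssim\delta$. Since
\[
2\p_1\mathfrak m_\xi+\varrho^{-1}(\p_1\varrho)\mathfrak m_\xi=-i\nu b\,(\sgn\xi_2)\,\mathfrak m_\xi,
\]
we have
\be\label{second}
\varrho^{-1}\p_1\big(\varrho\,\p_1(\mathfrak m_\xi e_\xi)\big)=\big[(-\xi_1^2+\nu b\,\xi_1\sgn\xi_2)\mathfrak m_\xi+O(\delta)\big]e_\xi .
\ee

Next, $\nabla_\xi\Lambda$ is bounded in $\W^9_\sigma$ for $\xi\in\R^2\setminus\{0\}$, by Lemma \ref{elem}(a). Together with Proposition \ref{symbol}, this gives $g(\cdot,\xi+\ell)-g(\cdot,\xi)=O(|\ell|)$ for $\ell\in\Z^2$. Hence
\be\label{comm}
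\begin{split}
e_{-\xi}\,\bG(\mathfrak m_\xi e_\xi)-\mathfrak m_\xi\,g(\cdot,\xi)
&=\sum_{\ell\neq0}\widehat{\mathfrak m_\xi}(\ell)\,e_\ell\,\big(g(\cdot,\xi+\ell)-g(\cdot,\xi)\big)\\
&=O(\delta).
\end{split}
\ee
We combine (\ref{dflat})--(\ref{comm}). The terms containing $b$ cancel, and we obtain
\be\label{conj}
\varrho^{-1}\big(\p_1\varrho\,\p_1+\bG\big)Me_\xi=\big[d(\xi)\,\mathfrak m_\xi+O(\delta w(\xi))\big]e_\xi .
\ee

\emph{Step 3: the Neumann series.} By Lemma \ref{elem}(b), $M-1$ has norm $\lesssim\delta$ on $\W^9_\sigma$. So $\varrho^{-1}J_0P_0M$ differs from $P_0/G_0(k^0)$ by an operator of norm $\lesssim\delta$. Divide (\ref{conj}) by $\tilde d(\xi)$ and recall (\ref{dw}). By Lemma \ref{gap}, we have $w/|\tilde d|\lesssim1$ and $|d/\tilde d|\leq1$. Lemma \ref{elem}(b) now shows that
\[
\varrho^{-1}\mathcal LM\,\tilde d(D)^{-1}=1+R,\qquad \|R\|\lesssim\delta,
\]
on the OE functions in $\W^9_\sigma$. The operator $R$ is uniformly bounded and its matrix entries are holomorphic in $(u,k)$, so it is holomorphic in the operator norm. The required right inverse is $M\tilde d(D)^{-1}(1+R)^{-1}\varrho^{-1}$.
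\end{proof}

\subsection{An approximate inverse for the extended system}

\begin{proposition}\label{approx}
There is $\delta_1>0$ such that, if $\delta<\delta_1$ in \textup{(\ref{small})}, there is a linear operator $\mathcal T=\mathcal T(u,\epsilon,k)$ with
\be\label{Tbounds}
\|\mathcal T\mathbf g\|_{\sigma,4}\lesssim\|\mathbf g\|_{\sigma,10},\qquad \|D_u\A\,\mathcal T\mathbf g-\mathbf g\|_{\sigma,0}\lesssim\|\A\|_{\sigma,1}\|\mathbf g\|_{\sigma,10}
\ee
for all $\mathbf g\in\mathrm{OE}\times\mathrm{EE}\times\mathrm{OO}\times\mathrm{EE}$. It is real and holomorphic in $(u,\epsilon,k)$, and $\mathcal T\mathbf g$ has the parities of $u$.
\end{proposition}
\begin{proof}
We first solve $\mathcal M\mathbf y=\mathbf g$ for $\mathbf g=(g_1,\dots,g_4)\in\W^{10}_\sigma$. The first two rows of (\ref{model}) are equivalent to
\[
\mathcal L\omega=g_1+\p_1(\varrho g_2/v),\qquad \zeta=\frac{\varrho}{Jv^2}(g_2-v\p_1\omega).
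\]
Proposition \ref{inverse} provides $\omega\in\W^9_\sigma$. Then $\zeta\in\W^8_\sigma$ and $T_3,T_4\in\W^5_\sigma$.

Set $\tilde Y_2=\p_1^{-1}(T_3-g_3)\in\W^5_\sigma$, which is EO. The third row holds for $Y_2=\tilde Y_2+\alpha(\theta_2)$, with any odd function $\alpha$. The fourth row becomes
\[
2\p_1Y_1-\alpha'-2\dot c/c^0=H,\qquad H:=g_4-T_4+\p_2\tilde Y_2-b\p_1\tilde Y_2\in\W^4_\sigma .
\]
The function $H$ is EE. Write $H=H_0+H_1(\theta_2)+H_2$, where $H_0$ is constant, $H_1$ has mean zero, and $H_2$ has mean zero in $\theta_1$. We take
\[
\dot c=-c^0H_0/2,\qquad \alpha=-\p_2^{-1}H_1,\qquad Y_1=\tfrac12\p_1^{-1}H_2 .
\]
This defines a bounded right inverse $\mathcal T_1:\W^{10}_\sigma\to\W^4_\sigma$ of $\mathcal M$.

By (\ref{KQ}), $\mathcal K\mathcal T_1$ has norm $\lesssim\delta$ on $\W^{10}_\sigma$. Hence $\mathcal T_1(1+\mathcal K\mathcal T_1)^{-1}$ is a right inverse of $\mathcal M+\mathcal K$. Apply it to $(Jg_1,\,g_2+Bg_1,\,g_3,\,g_4)$, and define $\mathcal T\mathbf g=\dot u$ by (\ref{good}). Then (\ref{Tbounds}) follows from Lemma \ref{lin}. Every step of the construction is real and holomorphic.
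\end{proof}

\section{Newton iteration and the proof of the main theorem}\label{newton}

\subsection{Solving the extended system}
Let $c(k)=k_1^{-1}(k_2/\nu)^{1/2}$ and $u_0(k)=(0,0,0,0,c(k))$. Note that $u_0(k^0)=u^0$.

\begin{proposition}\label{solve}
On a complex neighborhood of $(0,k^0)$ there is a real holomorphic map $(\epsilon,k)\mapsto u\in\W^{20}_{1/2}$ such that
\[
\A(u;\epsilon,k)=0,\qquad \|u-u_0(k)\|_{1/2,20}\lesssim|\epsilon| .
\]
\end{proposition}
\begin{proof}
Let $\delta_2=\frac12\min(\delta_0,\delta_1)$. We restrict the parameters so that
\[
|c(k)-c^0|+|\epsilon|+|k-k^0|<\delta_2/2 .
\]
Put $\sigma_n=\frac12+2^{-n-1}$ and $\sigma_n'=\frac12(\sigma_n+\sigma_{n+1})$. Starting from $u_0=u_0(k)$, define
\[
u_{n+1}=u_n-\mathcal T(u_n,\epsilon,k)\,\A(u_n;\epsilon,k),\qquad \mathfrak e_n=\|\A(u_n;\epsilon,k)\|_{\sigma_n,0},
\]
where $\mathcal T$ is taken at the width $\sigma_n'$. By (\ref{flatstate}), $\mathfrak e_0\lesssim|\epsilon|$.

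Suppose that $\|u_n-u_0\|_{\sigma_n,20}<\delta_2/2$. By (\ref{cauchy}), $\|\A(u_n)\|_{\sigma_n',10}\lesssim2^{10n}\mathfrak e_n$. The first bound in (\ref{Tbounds}) and another use of (\ref{cauchy}) give
\be\label{step}
\|u_{n+1}-u_n\|_{\sigma_{n+1},20}\lesssim2^{26n}\mathfrak e_n .
\ee
Suppose also that $\|u_{n+1}-u_0\|_{\sigma_{n+1},20}<\delta_2/2$. By Lemma \ref{Aholo} and the Cauchy inequalities, the second derivative of $\A$ is bounded on the segment from $u_n$ to $u_{n+1}$. Taylor's formula and the second bound in (\ref{Tbounds}) give
\[
\mathfrak e_{n+1}\lesssim2^{20n}\mathfrak e_n^2+\|u_{n+1}-u_n\|_{\sigma_{n+1},20}^2,\qquad\text{so}\qquad \mathfrak e_{n+1}\leq C2^{52n}\mathfrak e_n^2 .
\]
Thus $\beta_n=C2^{52(n+1)}\mathfrak e_n$ satisfies $\beta_{n+1}\leq\beta_n^2$.

If $|\epsilon|$ is small, then $\beta_0\leq1/2$, and the right sides of (\ref{step}) have a sum $\lesssim\beta_0\lesssim|\epsilon|$. Both suppositions therefore hold for all $n$, by induction. The sequence $u_n$ converges in $\W^{20}_{1/2}$, uniformly in $(\epsilon,k)$, to a zero of $\A$. Each $u_n$ is a real holomorphic function of $(\epsilon,k)$, and so is the limit.
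\end{proof}

\subsection{Proof of Theorem \ref{main}}
It remains to solve the scalar equation $\langle\psi\rangle=\epsilon$.

Let $k$ be real and close to $k^0$. We differentiate $\A_1=\A_2=0$ with respect to $\epsilon$ at $\epsilon=0$, where $u=u_0(k)$. At this point $h=\psi=0$, so the variations of $X$ and $c$ do not contribute. The derivatives $\dot h$ and $\dot\psi$ satisfy
\be\label{first}
\dot h=c\,\p_{x_1}\dot\psi,\qquad \big(G_0(D)+c^2\p_{x_1}^2\big)\dot\psi+\langle\dot\psi\rangle S=S,\qquad c^2k_1^2=k_2/\nu .
\ee
At $u_0(k)$, the operator $\mathcal L$ is a Fourier multiplier. Away from the frequencies $(\pm1,\pm1)$, its symbol is $J$ times that of $G_0(D)+c^2\p_{x_1}^2$. By Proposition \ref{inverse}, this symbol does not vanish for $\xi_1\neq0$. Hence (\ref{first}) gives
\be\label{firstorder}
\dot\psi=\frac{S}{1+\Delta(k)},\qquad \Delta(k):=G_0(k)-\frac{k_2}{\nu}.
\ee

The function $\langle\psi\rangle$ is holomorphic in $(\epsilon,k)$ and vanishes at $\epsilon=0$. So $\langle\psi\rangle/\epsilon$ is holomorphic, and it equals $(1+\Delta(k))^{-1}$ at $\epsilon=0$. Moreover,
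\[
\Delta(k^0)=0,\qquad \p_{k_1}\Delta(k^0)=\p_{k_1}G_0(k^0)>0 .
\]
By the implicit function theorem, the equation $\langle\psi\rangle/\epsilon=1$ has a real holomorphic solution $k_1=k_1(\epsilon,k_2)$ with $k_1(0,k_2^0)=k_1^0$. For real $(\epsilon,k_2)$ we obtain a solution of (\ref{steady}). At $\epsilon=0$ we have $\Delta(k)=0$, which is the relation $c^2k_1^2=G_0(k)$.

Finally, we return to the Eulerian variables. The map
\[
\theta\longmapsto(k_1X_1,k_2X_2)=\theta+(k_1X_1^\sharp,k_2X_2^\sharp)
\]
is holomorphic on $|\mathrm{Im}\,\theta|<1/2$, and it differs from the identity by $O(\epsilon)$ in $C^1$. For small complex $\epsilon$, the contraction principle gives an inverse on $|\mathrm{Im}\,\theta|<1/4$. This inverse is jointly holomorphic in $(\theta,\epsilon,k_2)$ and commutes with the periods. Let $\mathfrak h$ and $\Psi$ be the compositions of $\eta$ and $f$ with it. They are bounded and holomorphic, and (\ref{leading}) follows from (\ref{first}) and (\ref{firstorder}). After decreasing $\rho$ slightly, their Taylor series in $\epsilon$ converge as stated. \qed

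\section*{Appendix: Admissible wave vectors}

Here we prove Proposition \ref{dense}. Throughout, $n\geq1$ and $m\geq0$ are integers.

\medskip
\noindent\emph{Deep water.} We have $\nu=k_2/|k|=p/q$ and $\kappa=(1-\nu^2)/2$. The number $q\kappa=(q^2-p^2)/(2q)$ is not an integer, since $q$ does not divide $p^2$. This is condition (ii).

The number (\ref{divisors}) vanishes exactly when $n^2(1-\nu^2)+m^2\nu^2=n^4$. In that case $l=pm/n$ satisfies $l^2=q^2n^2-(q^2-p^2)$. So $l$ is a nonnegative integer, and
\[
(qn-l)(qn+l)=q^2-p^2 .
\]
The smaller factor $t=qn-l$ lies in $\{1,\dots,q-1\}$, and $t^2\equiv p^2\pmod q$. As $q$ is prime, either $t=q-p$ or $t=p$.

If $t=q-p$, then $qn+l=q+p$, which gives $n=1$ and $l=p$. If $t=p$, then $p$ divides $q^2$, so $p=1$ and $qn+l=q^2-1$. Adding the two factors gives $q=2n$, hence $q=2$ and $n=l=1$. In both cases $(n,m)=(1,1)$. This is condition (i). Fractions with prime denominator are dense in $(0,1)$, which proves the density.

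\medskip
\noindent\emph{Finite depth.} Fix a rational $\nu>0$. The curve $k_2=\nu G_0(k)$ is parametrized by $K=|k|$, through
\[
k_2=\nu K\tanh K,\qquad k_1^2=K^2(1-\nu^2\tanh^2K),\qquad \nu\tanh K<1 .
\]
On this curve $\kappa=(\coth^2K-\nu^2)/2$ is strictly decreasing. So (ii) fails for at most countably many $K$.

The number (\ref{divisors}) equals
\[
f_{n,m}(K)=\sqrt s\tanh\sqrt s-n^2K\tanh K,\qquad s=K^2\big(n^2+(m^2-n^2)\nu^2\tanh^2K\big).
\]
This is an analytic function of $K$ on the interval in question. Suppose that it vanishes identically. As $K\to0$,
\[
f_{n,m}(K)=\Big(\nu^2(m^2-n^2)-\frac{n^4-n^2}{3}\Big)K^4+O(K^6),
\]
so $3\nu^2(m^2-n^2)=n^4-n^2$. In particular $m\geq n$. Then $s>0$ for all $K>0$, and $f_{n,m}$ is analytic, hence zero, on all of $(0,\infty)$. Dividing by $K$ and letting $K\to\infty$, we get $\nu^2(m^2-n^2)=n^4-n^2$. The two relations force $n=m=1$.

Therefore (i) also fails for at most countably many $K$. Let $\mathcal E$ be the set of the corresponding values of $k_2$, taken over all rational $\nu$. It is countable, which proves (b). For fixed $k_2$, the function $k_1\mapsto k_2/G_0(k)$ is continuous and strictly decreasing. It therefore takes rational values on a dense set, and the density follows. \qed

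\end{document}
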